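\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CU}{\mathcal U}
\newcommand{\CO}{\mathcal O}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\sD}{\mathsf D}
\newcommand{\sH}{\mathsf H}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\hgt}{ht}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Gaudin models and quantum cohomology of convolution varieties}
\author{Claude}
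\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the equivariant quantum cohomology ring of every convolution of minuscule Schubert varieties in the affine Grassmannian of a simple group. It is the Whittaker reduction of an inhomogeneous Gaudin algebra of the Langlands dual Lie algebra, cyclotomic in types B and C. In simply-laced types, this presents it as the ring of functions on a scheme of opers with one irregular singularity. Restricting to slices, we obtain the description by trigonometric Gaudin algebras conjectured by Ilin, Kamnitzer and Rybnikov. We then show that setting the quantum parameters equal to $1$ and dividing by the $\hbar$-torsion gives the intersection cohomology of the singular slice, as predicted by McBreen and Proudfoot. Their prediction for general symplectic resolutions fails for the Hilbert scheme of three points in the plane.
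\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Convolution varieties}
Let $\fg$ be a complex simple Lie algebra, let $G^\vee$ be the adjoint group of the Langlands dual type, and let $\Gr=G^\vee((t))/G^\vee[[t]]$. Fix nonzero minuscule dominant weights $\lambda_1,\dots,\lambda_n$ of $\fg$, and put
$$\lambda=\sum_i\lambda_i,\qquad V=V(\lambda_1)\otimes\dots\otimes V(\lambda_n),\qquad X=\Gr^{\lambda_1}\tilde\times\cdots\tilde\times\Gr^{\lambda_n}.$$
The \emph{convolution variety} $X$ is a smooth projective tower of flag varieties, and it resolves the Schubert variety $\overline{\Gr}{}^\lambda$. By the geometric Satake correspondence, its cohomology is $V$. The aim of this paper is to describe its quantum product in terms of $\fg$.

The torus $A=T^\vee\times\C^\times$ acts on $X$, the second factor by loop rotation. We write
$$\bS=H_A^*(pt)=\C[\fh^*][\hbar],\qquad H_X=H_A^*(X),$$
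and denote by $a\in\fh^*$ the equivariant parameter of $T^\vee$. The Picard group of $X$ has a natural basis $D_1,\dots,D_n$, so there is one quantum parameter $q_i$ for each tensor factor. We put $z_i=\eta_iq_i$, where the sign $\eta_i$ is defined in Lemma \ref{le:sign}. We call $z=(z_1,\dots,z_n)$ \emph{admissible} if the $z_i$ are nonzero and distinct, and if moreover $z_i\ne-z_j$ when $\fg$ is not simply-laced.

\subsection{Gaudin models}
Suppose first that $\fg$ is simply-laced, and let $E$ be a highest root vector. The inhomogeneous Gaudin algebra $\CA_E(0,z_1,\dots,z_n)$ is a commutative subalgebra of $U\fg^{\otimes n+1}$. We replace the zeroth factor by its Rees algebra and let the other factors act on $V$. The quadratic Hamiltonians are then
$$\sH_i=\Omega^{(0i)}+z_iE^{(i)}+\hbar\sum_{j\ne i}\frac{z_i}{z_i-z_j}\Omega^{(ij)}.$$
The Gaudin algebra commutes with the diagonal $\fn_+$. Hamiltonian reduction at a nondegenerate character of $\fn_+$ therefore makes it act on $\bS\otimes V$. We call this action its \emph{Whittaker reduction}. Taking instead the zero character and $E=0$ gives the trigonometric Gaudin model of Ilin, Kamnitzer and Rybnikov \cite{IKR}. When $\fg$ is not simply-laced, we use the cyclotomic Gaudin algebras of Vicedo and Young \cite{VY} in both constructions.

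Our first main result is the following.

\begin{thm}\label{th:A}
The structure constants of the small $A$-equivariant quantum cohomology of $X$ are rational functions of $z$, regular at all admissible points. There is an isomorphism of $\bS$-modules $H_X\cong\bS\otimes V$, independent of $z$, with the following properties.
\begin{enumerate}
\item For every admissible $z$, the algebra of all quantum multiplications equals the Whittaker reduction of the Gaudin algebra.
\item Quantum multiplication by $D_i$ is the reduction of $\sH_i$, up to an additive scalar.
\end{enumerate}
\end{thm}

Thus the quantum connection of $X$ is a Knizhnik--Zamolodchikov connection with an irregular singularity. The Gaudin algebra does not depend on the order of the tensor factors. So the resolutions of $\overline{\Gr}{}^\lambda$ given by different orders have isomorphic quantum cohomology rings after analytic continuation.

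\subsection{Opers}
Theorem \ref{th:A} leads to a presentation by generators and relations. Let $d_l$ be the degrees of $\fg$. Section \ref{se:opers} gives the presentation for all values of the equivariant parameters. At $\hbar=1$ it reads as follows.

\begin{thm}\label{th:B}
Let $\fg$ be simply-laced, with Coxeter number $h$. For every $a$ and every admissible $z$, the quantum cohomology ring of $X$ at $(a,1)$ is the ring of functions on the scheme of $G^\vee$-opers
$$\partial_u+p_{-1}+\sum_lu^{-d_l}w_l(u)\,p_l$$
on $\mathbb P^1\setminus\{0,z_1,\dots,z_n,\infty\}$ satisfying these conditions.
\begin{enumerate}
\item At $0$ there is a regular singularity, with residue determined by $a$.
\item At $z_i$ there is a regular singularity, with residue determined by $\lambda_i$ and trivial monodromy.
\item At $\infty$ we have $w_l(u)=\delta_{d_l,h}\,cu+O(1)$, for a fixed constant $c\neq0$.
\end{enumerate}
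\end{thm}

\subsection{Slices in the affine Grassmannian}
For dominant $\mu\le\lambda$, let $Y_0\subset\overline{\Gr}{}^\lambda$ be the transversal slice at $t^\mu$, and let $Y\subset X$ be its preimage. Then $Y\to Y_0$ is a conical symplectic resolution \cite{KWWY}. Put $H_Y=H_A^*(Y)$.

\begin{thm}\label{th:C}
For every admissible $z$, the $A$-equivariant quantum cohomology ring of $Y$ is isomorphic to the image of the trigonometric Gaudin algebra in $\End_{\bS}(\bS\otimes V_\mu)$.
\end{thm}

For simply-laced $\fg$, this is the isomorphism of algebras predicted in \cite[Conjecture 1.8]{IKR}. There the algebra acts on a space of homomorphisms between universal Verma modules, following Ginzburg and Riche \cite{GR}. That space and $\bS\otimes V_\mu$ are lattices in the same module over $\operatorname{Frac}\bS$, so the two images agree. We construct the identification with cohomology directly, and do not use that of \cite{GR}.

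\subsection{Ring structure on intersection cohomology}
For a conical symplectic resolution $Y\to Y_0$, the decomposition theorem gives $H_Y=IH\oplus IH^\perp$, where $IH$ is the equivariant intersection cohomology of $Y_0$. Let $P$ be the subring of the quantum cohomology generated by $H_Y$ and the effective Novikov monomials. Let $R$ be the quotient of $P$ in which these monomials, twisted by signs, are set equal to $1$.

McBreen and Proudfoot \cite[Conjecture 2.5]{MP} conjectured that the map $H_Y\to R/\Ann(\hbar)$ is surjective with kernel $IH^\perp$. They proved this for hypertoric varieties, and pointed to affine Grassmannian slices as a case of particular interest. For slices they left the signs unspecified; we use the monomials in $z$. Let $R_{tor}\subset R$ be the ideal of elements killed by a power of $\hbar$.

\begin{thm}\label{th:D}
Let $Y\to Y_0$ be a resolved slice as above, in any type.
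\begin{enumerate}
\item The kernel of $H_Y\to R/\Ann(\hbar)$ is $IH^\perp$.
\item The map $IH\to R/R_{tor}$ is an isomorphism.
\item The resulting ring is the image of the one-point trigonometric Gaudin algebra in $\End_{\bS}(\bS\otimes V(\lambda)_\mu)$.
\end{enumerate}
\end{thm}

We do not prove that $R_{tor}=\Ann(\hbar)$. This is the one respect in which the theorem is weaker than the original conjecture for slices. The difference disappears when $\hbar$ is a nonzero number, so the theorem proves \cite[Conjecture 1.12]{IKR} in simply-laced types, and a cyclotomic version of it in the others. For general resolutions the conjecture needs a further hypothesis.

\begin{prop}\label{pr:E}
The McBreen--Proudfoot conjecture fails for the Hilbert scheme of three points in $\C^2$. It fails for both choices of sign, and also with $R_{tor}$ in place of $\Ann(\hbar)$.
\end{prop}

\subsection{Relation to earlier work}
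For $n=1$, the variety $X$ is a flag variety. The link between its quantum product and the operator $f+qE$, with $f$ principal nilpotent, is due to Golyshev and Manivel \cite{GM} and to Lam and Templier \cite{LT}. Danilenko \cite{Da} computed quantum multiplication by divisors on slices using stable envelopes, and identified it with the trigonometric Gaudin Hamiltonians in simply-laced types. For cotangent bundles of type A flag varieties, the whole ring was described in \cite{GRTV}.

The description of classical cohomology by Whittaker reduction is due to Bezrukavnikov and Finkelberg \cite{BF}. Hausel \cite{Ha} combined it with the cyclicity theorem of Feigin, Frenkel and Rybnikov \cite{FFR} to define ring structures on the intersection cohomology of Schubert varieties and slices. We use that cyclicity theorem in the same way. The new point in Theorem \ref{th:D} is that such a ring arises from counting curves.

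Our computation works on the projective variety $X$ and passes to slices at the end. As in \cite{BMO}, a deformation controls the product at $\hbar=0$. The remaining terms are then forced by commutativity, through the argument by which Jimbo \cite{Ji} determined trigonometric $R$-matrices.

\subsection{Organization}
Section 2 sets up the Gaudin algebras and their reduction. Section 3 treats classical cohomology, and Section 4 treats quantum multiplication by divisors. Theorems \ref{th:A}, \ref{th:B} and \ref{th:C} are proved in Section 5. Section 6 concerns the specialization at $z=1$.

\section{Notation and background}

All cohomology has complex coefficients, and all cohomological degrees are halved.

\subsection{Simple Lie algebras}
Fix $\fg=\fn_-\oplus\fh\oplus\fn_+$ and Chevalley generators $e_\alpha,f_\alpha$, indexed by the simple roots. Normalize the invariant form so that short roots have $(\alpha,\alpha)=2$, and use it to identify $\fh$ with $\fh^*$. In simply-laced types all roots count as short. Put
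$$f=\sum_{\alpha\text{ simple}}\tfrac{(\alpha,\alpha)}2f_\alpha,\qquad\text{so that }(f,e_\alpha)=1.$$
Let $\gamma$ be the highest short root, and let $h=\hgt\gamma+1$. A long root is a sum of two short ones, so every root $\alpha$ satisfies
\begin{equation}\label{eq:height}
|\hgt\alpha|\le(h-1)(\alpha,\alpha)/2.
\end{equation}

If $\fg$ is simply-laced, put $\tg=\fp=\fg$. Otherwise, since $\fg$ has a minuscule weight, it is $\mathfrak{sp}_{2r}$ or $\mathfrak{so}_{2r+1}$. It is then the fixed subalgebra of the diagram involution $\sigma$ of $\tg=\mathfrak{sl}_{2r}$ or $\mathfrak{so}_{2r+2}$, and we let $\fp$ be the $(-1)$-eigenspace. We call this the \emph{twisted case}. Here there is only one minuscule representation, and we extend it to the vector representation or to a half-spin representation of $\tg$.

In all cases the following facts are standard. The $\fg$-module $\fp$ is $V(\gamma)$, and it generates the Lie algebra $\tg$. The element $f$ is principal in $\tg$. The Cartan component $V(\lambda)\subset V$ is the same for $\fg$ and for $\tg$.

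Let $E\in\fp$ be a highest weight vector, and let $v_+\in V$ be the product of the highest weight vectors. Extend the form to $\tg$, and let $\Omega\in\fg\otimes\fg$ and $\Omega_\fp\in\fp\otimes\fp$ be the Casimir tensors.

The module $V(\lambda_i)$ has a basis $v_\nu$, $\nu\in W\lambda_i$, with $e_\alpha v_\nu=v_{\nu+\alpha}$ and $f_\alpha v_\nu=v_{\nu-\alpha}$. Here $v_\nu=0$ if $\nu$ is not a weight.

\begin{lem}\label{le:sign}
We can normalize $E$ so that $Ev_\nu=\eta_iv_{\nu+\gamma}$ for all $\nu\in W\lambda_i$, with a sign $\eta_i$ depending only on $\lambda_i$.
\end{lem}

\begin{proof}
The weights of $V(\lambda_i)$ are the shortest vectors in their coset of the root lattice. For simple $\alpha$ we have $(\alpha,\gamma)\ge0$ and
$$|\nu+\alpha+\gamma|^2+|\nu|^2=|\nu+\alpha|^2+|\nu+\gamma|^2+2(\alpha,\gamma).$$
So if $\nu$ and $\nu+\alpha+\gamma$ are weights, then $\nu+\alpha$ and $\nu+\gamma$ are weights too. Hence the operator $v_\nu\mapsto v_{\nu+\gamma}$ commutes with $\fn_+$. As $V(\gamma)$ occurs exactly once in $\End V(\lambda_i)$, this operator is proportional to $E$. In the twisted case we rescale $E$ to make $\eta_i=1$. Otherwise we take $E$ from a Chevalley basis, so that its nonzero matrix entries are $\pm1$.
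\end{proof}

\subsection{Gaudin algebras}
Let $U_\hbar\fg$ be the Rees algebra, with relations $xy-yx=\hbar[x,y]$, and put $\CU=U_\hbar\fg\otimes\End V$. The diagonal embedding is $\Delta(x)=x^{(0)}+\hbar\sum_ix^{(i)}$.

Let $S_l\in U(t^{-1}\tg[t^{-1}])$ be the Feigin--Frenkel generators, as in \cite[\S4.1]{IKR}. Each $S_l$ is a combination of monomials $x_1[-m_1]\cdots x_j[-m_j]$ with $\sum m_k=d_l$, where the $d_l$ are the degrees of $\tg$. Its symbol is an invariant polynomial $\Phi_l$ in the $x[-1]$, and $S_1$ is quadratic. For $x\in\tg$ define
$$x_m(u)=\frac{x^{(0)}}{u^m}+\hbar\sum_i\frac{x^{(i)}}{(u-z_i)^m}+\delta_{m,1}(x,E)$$
in the simply-laced case, and
$$x_m(u)=\frac{(x+\sigma x)^{(0)}}{u^m}+\hbar\sum_i\Bigl(\frac{x^{(i)}}{(u-z_i)^m}+\frac{(\sigma x)^{(i)}}{(u+z_i)^m}\Bigr)+2\delta_{m,1}(x,E)$$
in the twisted case.

In the simply-laced case, let $S_l(u)\in\CU(u)$ be obtained from $S_l$ by the substitution $x[-m]\mapsto\hbar^{m-1}x_m(u)$. Up to a rescaling by $\hbar$, these are the generating functions of the inhomogeneous Gaudin algebra \cite{FFT}.

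In the twisted case, we take the generating functions of \cite[\S2]{VY}, rescaled in the same way. They are computed recursively, by removing $x[-m]$ from the vacuum module at $u$ with the function $x(t-u)^{-m}+\sigma x(-t-u)^{-m}$. The second summand is regular at $t=u$, and acts there by a combination of the operators $u^{-m-k}(\sigma x)[k]$ with $k\ge0$. Consequently $S_l(u)$ is given by the same substitution in a fixed monomial expansion of $S_l$, plus a combination of terms
\begin{equation}\label{eq:corr}
(\hbar/u)^k\prod_j\hbar^{m_j-1}(x_j)_{m_j}(u),\qquad k\ge1,\quad k+\sum_jm_j=d_l.
\end{equation}
(The recursion also applies the antipode, up to sign. This only changes the choice of generators, because the Feigin--Frenkel subalgebra is the centralizer of $S_1$.)

In both cases the $S_l(u)$ commute with each other and with $\Delta(x)$ for all $x\in\fg$ centralizing $E$ \cite{FFT,VY}. So they commute with $\Delta(\fn_+)$, and they become $\fg$-invariant if we set $E=0$. Up to a factor and an additive scalar, the residue of $S_1(u)$ at $z_i$ is
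\begin{equation}\label{eq:H}
\sH_i=\Omega^{(0i)}+z_iE^{(i)}+\hbar\sum_{j\ne i}\frac{z_i^2\,\Omega^{(ij)}+z_iz_j\,\Omega_\fp^{(ij)}}{z_i^2-z_j^2}.
\end{equation}

The integral form of the Gaudin algebra is generated by the coefficients of the expansions
\begin{equation}\label{eq:local}
z_i^{d_l}S_l\bigl(z_i(1+\hbar s)\bigr)=\sum_{k\ge0}S_{l,i,k}\,s^{k-d_l}.
\end{equation}
Put $y_{ij}=z_i/(z_i-z_j)$. In the simply-laced case, $z_i^m\hbar^{m-1}x_m(u)$ at $u=z_i(1+\hbar s)$ equals
\begin{equation}\label{eq:subst}
\frac{x^{(i)}}{s^m}+\frac{\hbar^{m-1}x^{(0)}}{(1+\hbar s)^m}+\sum_{j\ne i}\frac{(\hbar y_{ij})^mx^{(j)}}{(1+\hbar y_{ij}s)^m}+\delta_{m,1}z_i(x,E).
\end{equation}
In the twisted case $x^{(0)}$ becomes $(x+\sigma x)^{(0)}$, the last term doubles, and there is a second sum of the same shape with $z_i/(z_i+z_j)$ in place of $y_{ij}$.

Let $\Lambda$ be the ring generated by the $z_i$ and the $y_{ij}$, together with the $z_i/(z_i+z_j)$ in the twisted case. Then $S_{l,i,k}\in\CU\otimes\Lambda$. When $\hbar\ne0$ and $z$ is admissible, these coefficients generate the same algebra as the values $S_l(u)$.

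\subsection{Opers and the cyclicity theorem}
An oper with a regular singularity on the disc has the canonical form
$$\partial_s+p_{-1}+\sum_{l}\sum_{k\ge0}v_{l,k}s^{k-d_l}p_l.$$
For a dominant weight $\xi$ of $\tg$, let $\mathcal J_\xi\subset\C[v_{l,k}]$ be the ideal of opers with residue determined by $\xi$ and trivial monodromy. It is homogeneous for the grading $\deg v_{l,k}=k$. We choose the $S_l$ to match the canonical coordinates, as in \cite[\S2]{Ry}.

Substituting $x[-m]\mapsto xs^{-m}+\delta_{m,1}(x,f)$ in $S_l$ gives a series $\sum_kF_{l,k}s^{k-d_l}$. Here $F_{l,k}\in U\tg$, and $F_{l,k}=0$ for $k\ge d_l$.

\begin{thm}[{\cite[Theorem B]{FFR}, \cite[Theorem 5.7]{FFT}}]\label{th:FFR}
\leavevmode
\begin{enumerate}
\item The $F_{l,k}$ generate $V(\xi)$ from its highest weight vector. The kernel of the map $\C[v_{l,k}]\to\End V(\xi)$, $v_{l,k}\mapsto F_{l,k}$, is generated by $\mathcal J_\xi$ and the $v_{l,k}$ with $k\ge d_l$.
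\item In an untwisted inhomogeneous Gaudin model with finite-dimensional modules, the Laurent coefficients of the $S_l(u)$ at a point carrying $V(\xi)$ satisfy the equations $\mathcal J_\xi$.
\end{enumerate}
\end{thm}

Part (1) also holds with $2f$ in place of $f$, by conjugation.

\subsection{Whittaker reduction}
Let $\mathcal K\subset\CU$ be the left ideal generated by $\Delta(x)-(f,x)$ for $x\in\fn_+$. By the PBW theorem, $\CU=\mathcal K\oplus(U_\hbar\fb_-\otimes\End V)$. Project to the second summand, and then apply the character $U_\hbar\fb_-\to\bS$ that kills $\fn_-$ and sends $x\in\fh$ to $(a-\hbar\rho,x)$. On $\fn_+$-invariants this gives an algebra homomorphism
$$\psi:\CU^{\fn_+}\to\End_{\bS}(M),\qquad M:=\bS\otimes V.$$
Modulo $\hbar$, it is the evaluation of $S(\fg)$ at $f+a$. Replacing $f$ by $0$ gives a homomorphism $\psi_0$, which is the reduction used in \cite[\S5.1]{IKR} with $\theta=a-\hbar\rho$. By the \emph{trigonometric Gaudin algebra} we mean the $\bS$-algebra generated by the $\psi_0(S_{l,i,k})$ with $E=0$.

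The \emph{depth} of a weight $\mu$ of $V$ is $\hgt(\lambda-\mu)$. We grade $V$ by depth, and put $\deg a=\deg\hbar=1$, $\deg z_i=\deg u=h$ and $\deg y_{ij}=0$. Then $\psi(S_{l,i,k})$ has degree $k$, and $u^{d_l}\psi(S_l(u))$ has degree $d_l$. Let $\CB$ be the commutative $\bS\otimes\Lambda$-algebra generated by the $\psi(S_{l,i,k})$.

\begin{prop}\label{pr:cyclic}
We have $\CB v_+=M\otimes\Lambda$.
\end{prop}

\begin{proof}
Reduce modulo $a,\hbar,z_1,\dots,z_n$. The terms \eqref{eq:corr} vanish. By \eqref{eq:subst}, the operator $\psi(S_{l,i,k})$ becomes $F_{l,k}$ acting on the $i$th factor, with $2f$ in place of $f$ in the twisted case. Now apply Theorem \ref{th:FFR}(1) and the graded Nakayama lemma.
\end{proof}

The definitions and this proof apply equally to $E=0$, and to any irreducible $\tg$-modules as tensor factors.

\section{Classical cohomology}

\subsection{Fixed points and divisors}
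Let $\mathrm{pr}_i:X\to\Gr$ be the $i$th projection. The $A$-fixed points of $X$ are indexed by sequences $p=(\nu_1,\dots,\nu_n)$ with $\nu_i\in W\lambda_i$. We have $\mathrm{pr}_i(p)=t^{\mu_i}$, where $\mu_i=\nu_1+\dots+\nu_i$ and $\mu_0=0$. The \emph{depth} of $p$ is that of $\mu_n$. The module $H_X$ is free over $\bS$, has the same Hilbert series as $M$, and embeds in $\bigoplus_p\bS$.

Let $\phi\in\C[\fh^*]^W$ be homogeneous. The fibre at $t=0$ of the $i$th tautological $G^\vee$-bundle has a characteristic class with restrictions $\phi(a+\hbar\mu_i)$. Modulo $\hbar$ this does not depend on $i$. So there are classes $b_{\phi,i}\in H_X$ with
$$b_{\phi,i}|_p=\hbar^{-1}\bigl(\phi(a+\hbar\mu_i)-\phi(a+\hbar\mu_{i-1})\bigr).$$
We let $D_i=b_{\phi,i}$ for $\phi=\frac12(a,a)$. Then $D_1+\dots+D_i=c_1(\mathrm{pr}_i^*\CO(1))$, and $c_1(X)=h\sum_iD_i$ in $H^2(X)$. Since $D_i|_p\equiv(a,\nu_i)$ modulo $\hbar$, the $D_i$ separate the fixed points, even at $\hbar=0$.

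\subsection{The Whittaker model}
Let $Z_\phi$ be the central element of $U_\hbar\fg$ with Harish-Chandra image $\phi$. Let $Z_{\phi,i}\in\CU$ be its image under $x\mapsto x^{(0)}+\hbar\sum_{j\le i}x^{(j)}$. The operators
$$B_{\phi,i}=\psi\bigl(\hbar^{-1}(Z_{\phi,i}-Z_{\phi,i-1})\bigr)\in\End_\bS(M)$$
commute. We write $\sD_i$ for $B_{\phi,i}$ when $\phi=\frac12(a,a)$. Up to an additive scalar,
\begin{equation}\label{eq:JM}
\sD_i=\psi\Bigl(\Omega^{(0i)}+\hbar\sum_{j<i}\Omega^{(ij)}\Bigr).
\end{equation}
Thus $\sD_i$ is the sum of $f^{(i)}+a^{(i)}$ and $\hbar$ times a constant weight-preserving matrix.

Let $K=\operatorname{Frac}\bS$, and let $M^{\ge k}\subset M$ be the span of the vectors of depth at least $k$. The first part of the next proposition is essentially a special case of \cite{BF}. We include a proof in the form that we need.

\begin{prop}\label{pr:classical}
\leavevmode
\begin{enumerate}
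\item There is an isomorphism of graded $\bS$-modules $H_X\cong M$ that takes $1$ to $v_+$ and the cup product with $D_i$ to $\sD_i$.
\item It identifies $M^{\ge k}$ with the classes vanishing at all fixed points of depth less than $k$.
\item Let $M_{[\mu]}\subset K\otimes_\bS M$ consist of the classes supported at fixed points with $\mu_n=\mu$. It is stable under $\psi(\CU^\fg)$. As a $\CU^\fg$-module, it is isomorphic to $K\otimes V_\mu$ with the action $\psi_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\hbar=1$, and let $\widehat M(a)=\Hom_{U\fb_-}(U\fg,\C_{a-\rho})$. Consider the vectors of $\widehat M(a)\otimes V$ on which $\fn_+$ acts by the character $(f,\cdot)$. Evaluation at $1\in U\fg$ identifies this space with $V$, and $\CU^{\fn_+}$ acts on it through $\psi$. For generic $a$, central characters give
$$\widehat M(a)\otimes V(\lambda_i)=\bigoplus_{\nu\in W\lambda_i}\widehat M(a+\nu),$$
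and each summand contains one line of such vectors. Iterating this and using homogeneity, we obtain a decomposition $K\otimes_\bS M=\bigoplus_pM_p$ into lines. The operator $B_{\phi,i}$ acts on $M_p$ by $b_{\phi,i}|_p$.

So the $\bS$-subalgebra $B\subset H_X$ generated by the $b_{\phi,i}$ acts faithfully on $M$. Modulo $a$ and $\hbar$, the operator $B_{\phi,i}$ is $d\phi(f)^{(i)}$. By Kostant's theorem the elements $d\phi(f)$ span the centralizer of $f$. This centralizer generates a minuscule representation from its highest weight vector \cite{Gi,Pa}. By the Nakayama lemma $Bv_+=M$, and hence $B\cong M$. Comparing Hilbert series gives $B=H_X$, which proves (1).

The direct summand $M^{\ge k}$ is stable under the $\sD_i$, so its $K$-span is a sum of lines $M_p$. Modulo $\hbar$, the operator $\sum_i\sD_i$ acts by $(a,\mu)$ on the weight $\mu$ part of $M^{\ge k}/M^{\ge k+1}$, and its eigenvalue on $M_p$ is $(a,\mu_n)$. So the lines that occur are those of depth at least $k$. This proves (2).

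The spaces $M_{[\mu]}$ are the eigenspaces of $\sum_i\sD_i$. Any $x\in\CU^\fg$ commutes with $Z_{\phi,0}$ and $Z_{\phi,n}$, so $\psi(x)$ preserves them. Moreover $\psi(x)-\psi_0(x)$ increases depth. If $\mu$ has depth $k$, the projection to $K\otimes_\bS(M^{\ge k}/M^{\ge k+1})$ therefore gives the isomorphism in (3).
\end{proof}

From now on we identify $H_X$ with $M$.

\section{Quantum multiplication by divisors}

For a curve class $d$, put $d_i=D_i\cdot d$ and $|d|=\sum_id_i$. In this section $d_i$ always has this meaning. We regard $d$ as an element of $\mathbb Z^n$, with standard basis $\be_i$. If $d$ is effective, then all the partial sums $d_1+\dots+d_i$ are nonnegative. So the quantum product is a power series in $z_1/z_2,\dots,z_{n-1}/z_n,z_n$, and we embed $\Lambda$ in this power series ring.

For $j<k$ and $m\ge1$, let $L_m^{(jk)}$ be $\Omega_\fp^{(jk)}$ if $m$ is odd and $\Omega^{(jk)}$ if $m$ is even, in each case minus its eigenvalue on $v_+$.

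\begin{thm}\label{th:div}
Quantum multiplication by $D_i$ is given by
\begin{equation}\label{eq:div}
D_i*=\sD_i+z_iE^{(i)}-\hbar\sum_{j<k}(\delta_{ij}-\delta_{ik})\sum_{m\ge1}(z_j/z_k)^mL_m^{(jk)}.
\end{equation}
\end{thm}

By \eqref{eq:H} and \eqref{eq:JM}, the right hand side is $\psi(\sH_i)$ plus a scalar. In particular, the right hand sides for different $i$ commute.

The divisor equation gives
$$D_i*=\sD_i+\sum_{d\ne0}d_i\,z^dN_d,$$
where $N_d$ is the $\bS$-linear operator defined by the two-point invariants of class $d$, multiplied by $\prod_i\eta_i^{d_i}$. It has degree $1-h|d|$. Since $D_i*1=D_i$, we have $N_dv_+=0$. We determine these operators in four steps.

\subsection{Step 1. Reduction modulo $\hbar$}
The Beilinson--Drinfeld convolution variety is a smooth projective $T^\vee$-equivariant family over $\mathbb A^n$. Its central fibre is $X$, and its general fibre is $\prod_i\Gr^{\lambda_i}$. The fixed points form disjoint sections. By deformation invariance, $X$ and $\prod_i\Gr^{\lambda_i}$ have the same $T^\vee$-equivariant quantum cohomology, compatibly with restriction to fixed points. The class $D_i$ corresponds to the hyperplane class $D$ of the $i$th factor.

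In the Schubert basis $s_\nu$ of that factor, the quantum Chevalley formula \cite{Mi} reads
$$D*s_\nu=(a,\nu)s_\nu+\sum_{\alpha\text{ simple}}\tfrac{(\alpha,\alpha)}2s_{\nu-\alpha}+q_i\,s_{\nu+\gamma}.$$
The map $\bigotimes s_{\nu_i}\mapsto\bigotimes v_{\nu_i}$ thus takes $1$ to $v_+$, and the cup product with $D_i$ to $f^{(i)}+a^{(i)}$. As the $D_i$ separate fixed points, it is the reduction of our identification modulo $\hbar$. Lemma \ref{le:sign} now gives
\begin{equation}\label{eq:modh}
D_i*\equiv\sD_i+z_iE^{(i)}\pmod\hbar.
\end{equation}

\subsection{Step 2. A degree bound}
An irreducible $A$-invariant curve in $\Gr$ joins two points $t^\mu$ and $t^{\mu+k\alpha}$, and has degree $|k|(\alpha,\alpha)/2$. Suppose that two fixed points of $X$ lie on an $A$-fixed stable map of class $d$. Its image under $\mathrm{pr}_n$ is connected and has degree at most $|d|$. By \eqref{eq:height}, the depths of the two points differ by at most $(h-1)|d|$. Virtual localization and Proposition \ref{pr:classical}(2) then give
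$$N_dM^{\ge k}\subset M^{\ge k-(h-1)|d|}.$$

A matrix entry of $N_d$ from depth $k$ to depth $k'$ is homogeneous of degree $k+1-h|d|-k'$. So every nonzero entry has degree at most $1-|d|$. If $|d|\ge1$, then $N_d$ is constant, and is therefore determined by \eqref{eq:modh}. If $|d|=0$, then $N_d$ is divisible by $\hbar$ and its entries have degree at most one. We conclude that
\begin{equation}\label{eq:shape}
D_i*=\sD_i+z_iE^{(i)}+\hbar\sum_{d\ne0,\ |d|=0}d_i\,z^dC_d,\qquad C_d\in\End V,\quad C_dv_+=0.
\end{equation}

\subsection{Step 3. Only two tensor factors interact}
Fix $d\ne0$ with $|d|=0$. Take $c,c'\in\C^n$ with $c\cdot d=0$ and $c'\cdot d=1$. The operators $\sum c_iD_i*$ and $\sum c'_iD_i*$ commute. The coefficient of $\hbar z^d$ in their commutator gives
$$\Bigl[\sum_ic_i(f+a)^{(i)},\,C_d\Bigr]=0\qquad\text{for all }a\in\fh.$$
For $c=(1,\dots,1)$, this says that $C_d$ commutes with the diagonal $\fb_-$. As $\End V$ is finite-dimensional, $C_d$ is $\fg$-invariant. For any $c\in d^\perp$, the set of $x\in\fg$ with $[\sum c_ix^{(i)},C_d]=0$ is then a nonzero ideal, so it is all of $\fg$.

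Let $\mathcal C\subset\C^n$ be the set of $c$ such that $[\sum c_ix^{(i)},C_d]=0$ for all $x\in\fg$. It contains the hyperplane $d^\perp$. Since $[\fg,\fg]=\fg$, it is a unital subalgebra for the coordinatewise product. If $\mathcal C=\C^n$, then $C_d$ is a scalar, hence zero. Otherwise $\mathcal C=d^\perp=\{c:c_j=c_k\}$ for some $j<k$.

So $C_d$ vanishes unless $d=m(\be_j-\be_k)$ with $j<k$ and $m\ge1$. In that case it is $\fg$-invariant and acts only on the factors $j$ and $k$.

\subsection{Step 4. A recursion}
Fix $j<k$, and abbreviate $C_{m(\be_j-\be_k)}$ to $C_m$. The coefficient of $z_j^mz_k^{1-m}$ in $[D_j*,D_k*]=0$ gives
\begin{align*}
\hbar\,[C_1,E^{(k)}]&=[\sD_k,E^{(j)}],\\
m\,[C_m,E^{(k)}]&=(m-1)\,[E^{(j)},C_{m-1}]\qquad(m\ge2).
\end{align*}
The right hand sides of \eqref{eq:div} also commute and have the form \eqref{eq:shape}. So the operators $C'_m=-\frac1mL_m^{(jk)}$ satisfy the same equations.

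Assume by induction that $m=1$ or $C_{m-1}=C'_{m-1}$. Then $C_m-C'_m$ commutes with $E^{(k)}$. Being $\fg$-invariant, it commutes with $\fp^{(k)}$, and hence with $\tg^{(k)}$. It therefore acts only on the factor $j$, and is a scalar by $\fg$-invariance. It kills $v_+$, so it is zero. This proves Theorem \ref{th:div}.\qed

\section{The quantum cohomology ring}

\subsection{Convolution varieties}
The following statement implies Theorem \ref{th:A}, in view of Theorem \ref{th:div}.

\begin{thm}\label{th:ring}
The module $H_X\otimes\Lambda$ is closed under the quantum product, and the algebra of quantum multiplications by its elements equals $\CB$.
\end{thm}

\begin{proof}
Extend scalars to the fraction field of the ring of Novikov series over $\bS$. A generic linear combination of the $D_i*$ has distinct eigenvalues, because this is so at the origin of the Novikov variables. Its commutant therefore has dimension $\dim V$. The commutant contains the algebra of quantum multiplications, which has the same dimension, so the two coincide.

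By Theorem \ref{th:div}, every $b\in\CB$ commutes with the $D_i*$. Hence $b$ is quantum multiplication by $bv_+$. By Proposition \ref{pr:cyclic}, the vector $bv_+$ runs over all of $H_X\otimes\Lambda$.
\end{proof}

\subsection{Presentation by opers}\label{se:opers}
In this subsection $\fg$ is simply-laced, so that $h$ is its Coxeter number. Consider the rational function $u^{d_l}\psi(S_l(u))$.

At $u=0$ it is regular. Its value $\phi_l\in\bS$ is the Harish-Chandra image of the central element obtained from $S_l$ by $x[-m]\mapsto\hbar^{m-1}x$.

At $u=\infty$, the coefficient of $u^k$ is polynomial in $z$ and has degree $d_l-kh$. It commutes with the $D_i*$, so it is quantum multiplication by a class of that degree. Since $d_l\le h$, the only positive power of $u$ that can occur is $u$ itself, when $d_l=h$, and its coefficient is a constant. Setting $a=\hbar=0$ shows that this constant is $\Phi_l(f+E)$. By Kostant's theorem $f+E$ is regular semisimple, and $\Phi_l(f+E)\ne0$ exactly when $d_l=h$.

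Together with \eqref{eq:local}, this shows that $u^{d_l}\psi(S_l(u))$ has the form
\begin{equation}\label{eq:w}
w_l(u)=\phi_l+\Phi_l(f+E)\,u+\sum_{i=1}^n\sum_{m=1}^{d_l}\hbar^m\,w_{l,i,m}\bigl((u/z_i-1)^{-m}-(-1)^m\bigr),
\end{equation}
with $w_{l,i,m}\in\CB$ of degree $d_l-m$.

Now regard the $w_{l,i,m}$ as independent variables, and let $\mathcal R$ be the polynomial ring in them over $\bS\otimes\Lambda$. Using \eqref{eq:w}, expand
$$(1+\hbar s)^{-d_l}\,w_l\bigl(z_i(1+\hbar s)\bigr)=\sum_{k\ge0}v^{(i)}_{l,k}\,s^{k-d_l}.$$
The coefficients lie in $\mathcal R$, because $(u/z_j-1)^{-1}=(y_{ij}-1)/(1+\hbar y_{ij}s)$ for $j\ne i$. Let $\mathcal J\subset\mathcal R$ be generated by the ideals $\mathcal J_{\lambda_i}$ evaluated at the $v^{(i)}_{l,k}$, for $i=1,\dots,n$.

\begin{thm}\label{th:opers}
The ring $(H_X\otimes\Lambda,*)$ is isomorphic to $\mathcal R/\mathcal J$.
\end{thm}

\begin{proof}
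The natural map $\mathcal R\to\CB$ sends $v_{l,k}^{(i)}$ to $\psi(S_{l,i,k})$, so it is onto. For $\hbar\ne0$, the element $S_{l,i,k}$ is $(\hbar z_i)^k$ times the corresponding Laurent coefficient in the usual Gaudin model. Finite-dimensional modules placed at $0$ separate the elements of $U\fg$. So Theorem \ref{th:FFR}(2) and the homogeneity of $\mathcal J_{\lambda_i}$ show that $\mathcal J$ maps to zero.

Acting on $v_+$ gives a graded surjection from $\mathcal R/\mathcal J$ onto the free module $M\otimes\Lambda$. Modulo $a,\hbar,z_1,\dots,z_n$, we have $v^{(i)}_{l,k}=w_{l,i,d_l-k}$ for $k<d_l$, and $v^{(i)}_{l,k}=0$ for $k\ge d_l$. By Theorem \ref{th:FFR}(1), the surjection becomes an isomorphism after this reduction. Its kernel is a direct summand, so it vanishes by the graded Nakayama lemma.
\end{proof}

At $\hbar=1$, the functions \eqref{eq:w} are exactly those with the local behaviour required in Theorem \ref{th:B}, and $\mathcal J$ imposes the residue and monodromy conditions at the $z_i$. This proves Theorem \ref{th:B}.

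\subsection{Slices}
Let $*_0$ be the product on $H_X$ obtained by omitting all terms with $|d|>0$. In $\Lambda$, this means dividing by the ideal of elements of positive degree. By \eqref{eq:subst}, on the Gaudin side it means setting $E=0$.

\begin{prop}\label{pr:slice}
The restriction $H_X\to H_Y$ is surjective. Its kernel consists of the classes vanishing at the fixed points with $\mu_n=\mu$. It takes $*_0$ to the quantum product of $Y$.
\end{prop}

\begin{proof}
An open neighbourhood of $t^\mu$ in $\overline{\Gr}{}^\lambda$ is $A$-equivariantly the product of $Y_0$ and an affine space $\mathbb A$. Its preimage in $X$ is $U\cong\mathbb A\times Y$. The smooth variety $Y$ retracts onto a projective variety, so $H^*(U)=H^*(Y)$ is pure. The restriction from the smooth compactification $X$ is therefore surjective. The same holds equivariantly, and $H_Y$ is free over $\bS$. The description of the kernel follows by localization.

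Surjectivity also lets us identify curve classes of $Y$ with their images in $X$. A stable map with $|d|=0$ is contracted by $\mathrm{pr}_n$. So the stable maps of such a class with a marked point in $U$ are precisely the stable maps to $\mathbb A\times Y$, and they form an open substack. Pushforward of the virtual class by evaluation commutes with restriction to $U$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Fix an admissible $z$. By Theorem \ref{th:ring} and Proposition \ref{pr:slice}, the quantum cohomology ring of $Y$ is the image in $\End_\bS(H_Y)$ of the Gaudin algebra with $E=0$. This algebra lies in $\CU^\fg$. By Proposition \ref{pr:classical}(3),
$$K\otimes_\bS H_Y\cong M_{[\mu]}\cong K\otimes V_\mu,$$
where the action on the last space is the trigonometric one. Both $H_Y$ and $\bS\otimes V_\mu$ are torsion-free, so they have the same annihilator.
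\end{proof}

\section{Specialization of the quantum parameters}

\subsection{The intersection cohomology summand}
Write $V=V(\lambda)\oplus V'$ as a $\tg$-module, and put
$$C=\tfrac12\sum_{j<k}\bigl(L_1^{(jk)}+L_2^{(jk)}\bigr).$$
This is a nonzero multiple of the diagonal Casimir operator of $\tg$ minus its value on $V(\lambda)$. So $C$ is zero on $V(\lambda)$, and semisimple and invertible on $V'$. By Propositions \ref{pr:classical}(3) and \ref{pr:slice}, it acts on $H_Y$. We obtain $H_Y=I\oplus I'$, where $I=\ker C$ and $I'=\operatorname{im}C$ are the images of $\bS\otimes V(\lambda)$ and $\bS\otimes V'$.

\begin{lem}
We have $I=IH$ and $I'=IH^\perp$.
\end{lem}

\begin{proof}
Consider the operators given by the non-diagonal components of $Y\times_{Y_0}Y$. By \cite[Corollary 2.3]{MP}, their common kernel is $IH$, and the sum of their images is $IH^\perp$. By \cite{BMO}, the operator $N_d/\hbar$ on $H_Y$ is a linear combination of these operators and the identity. It kills $1\in IH$, so the identity does not occur.

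By Theorem \ref{th:div}, $C$ is a linear combination of the $N_d/\hbar$. Thus $IH\subset I$ and $I'\subset IH^\perp$. Both $IH$ and $I$ have rank $\dim V(\lambda)_\mu$, by geometric Satake and Proposition \ref{pr:classical}(3) respectively. So the two direct sum decompositions agree.
\end{proof}

Let $\CB_1$ be the Whittaker reduction of the one-point Gaudin algebra with $E=0$ and $z_1=1$, where $\tg$ acts diagonally on $V$. It commutes with $C$ and acts on $H_Y$. By Proposition \ref{pr:cyclic}, applied to the single factor $V(\lambda)$, we have $\CB_1\cdot1=I$. This identifies $I$ with a quotient ring of $\CB_1$, whose product we denote by $\circ$. As in the proof of Theorem \ref{th:C}, this ring is the image of the one-point trigonometric Gaudin algebra in $\End_\bS(\bS\otimes V(\lambda)_\mu)$. So part (3) of Theorem \ref{th:D} amounts to identifying the product on $R/R_{tor}$ with $\circ$.

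\subsection{Proof of Theorem \ref{th:D}}
Put $z_i=e^{\epsilon_i}$. Let $\CO=\C[[\epsilon_1,\dots,\epsilon_n]]$, with maximal ideal $\fm$, and let $\delta=\prod_{j<k}(\epsilon_j-\epsilon_k)$. By Section 5, the quantum product is defined on $H_Y\otimes\CO[\delta^{-1}]$. The ring $\CO$ is flat over the ring of effective Novikov monomials of $Y$. We may therefore replace $P$ by the $\CO$-subalgebra generated by $H_Y$, and then $R=P/\fm P$.

We use two kinds of quantum multiplication operators that preserve $H_Y\otimes\CO$.
\begin{itemize}
\item The first is $\Theta=\sum_i\epsilon_iD_i*$. Summing the geometric series in \eqref{eq:div} gives
$$\Theta=\sum_i\epsilon_i\sD_i-\hbar\sum_{j<k}(\epsilon_j-\epsilon_k)\frac{x_{jk}L_1^{(jk)}+x_{jk}^2L_2^{(jk)}}{1-x_{jk}^2},\qquad x_{jk}=e^{\epsilon_j-\epsilon_k}.$$
So $\Theta$ is regular, and $\Theta\equiv\hbar C$ modulo $\fm$.
\item The second kind consists of the operators $\psi(S_l(u))$ with $E=0$, for complex numbers $u\ne0,\pm1$. Modulo $\fm$ they become the one-point operators, and these generate $\CB_1[\hbar^{-1}]$ over $\bS[\hbar^{-1}]$.
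\end{itemize}

\emph{Step 1. The image of $\hbar I'$ in $R$ is zero.} For $\beta\in H_Y$, the class $\Theta\beta=\sum_i\epsilon_i(D_i*\beta)$ lies in $\fm P$. It is congruent to $\hbar C\beta$ modulo $\fm(H_Y\otimes\CO)$. Hence $\hbar C\beta\in\fm P$.

\smallskip
\emph{Step 2. The projection $H_Y\to I$ extends to a ring homomorphism $\varphi:R\to(I[\hbar^{-1}],\circ)$.} Let $\widehat\bS=\bS[\hbar^{-1}][[\epsilon_1,\dots,\epsilon_n]]$ and $\widehat H=H_Y\otimes_\bS\widehat\bS$. The operator $\hbar C$ is zero on $I$ and invertible on $I'[\hbar^{-1}]$. By Hensel's lemma, there is an idempotent operator $\pi\in\widehat\bS[\Theta]$ that reduces to the projection onto $I[\hbar^{-1}]$.

Let $\mathcal Q$ be the $\widehat\bS$-algebra generated by both kinds of operators. It contains $\pi$ and preserves $\widehat H$. Since $\CB_1\cdot1=I$, the Nakayama lemma gives
$$\pi\widehat H=\mathcal Q\pi\cdot1.$$
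All elements of $\mathcal Q$ are quantum multiplications. It follows that $\pi\widehat H$ is closed under $*$, and that its reduction modulo $\fm$ is $(I[\hbar^{-1}],\circ)$.

As $\pi$ is an idempotent quantum multiplication, it defines a ring homomorphism $\widehat H[\delta^{-1}]\to\pi\widehat H[\delta^{-1}]$. This takes $H_Y$ into the subring $\pi\widehat H$, so it takes all of $P$ into $\pi\widehat H$. Reducing modulo $\fm$ gives $\varphi$.

\smallskip
\emph{Step 3. The map $I[\hbar^{-1}]\to R[\hbar^{-1}]$ is onto.} Let $b\in I$. For some $k$, there is a polynomial $Q$ over $\bS$ in the operators of the second kind such that $Q\cdot1\equiv\hbar^kb$ modulo $\fm(H_Y\otimes\CO)$. For $\beta\in H_Y$ we get
$$\hbar^k\,b*\beta\equiv(Q\cdot1)*\beta=Q\beta\pmod{\fm P},$$
and $Q\beta$ lies in $H_Y\otimes\CO$. By Step 1, $H_Y[\hbar^{-1}]$ and $I[\hbar^{-1}]$ have the same image in $R[\hbar^{-1}]$. We have just shown that this image is a subring. Since it contains generators of $R[\hbar^{-1}]$, it is the whole ring.

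\smallskip
By Steps 2 and 3, $\varphi$ becomes an isomorphism after inverting $\hbar$. Hence $\ker\varphi=R_{tor}$. The image of $\varphi$ is the subring generated by $I$, and this is $I$ itself, because $I$ is closed under $\circ$. This proves parts (2) and (3). The kernel of $H_Y\to R/\Ann(\hbar)$ contains $I'$ by Step 1, and is contained in $I'$ by Step 2. This proves part (1).\qed

\subsection{The Hilbert scheme of three points}
The preceding proof uses a single point, $z=1$, at which the residues of the quantum corrections cut out the intersection cohomology. For Hilbert schemes the poles lie at different roots of unity, and such a point need not exist.

\begin{proof}[Proof of Proposition \ref{pr:E}]
Let $\C^\times$ act by scaling on $\C^2$, and set its equivariant parameter equal to $1$. The variety $\operatorname{Sym}^3\C^2$ is a contractible finite quotient of a vector space, so $IH$ has rank one. It is therefore enough to find two distinct homomorphisms from this specialization of $R$ to $\C$.

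The cohomology of the Hilbert scheme has the Nakajima basis $1=|1,1,1\rangle$, $D=-|2,1\rangle$ and $\beta=|3\rangle$. The divisor formula of Okounkov and Pandharipande \cite{OP}, at $t_1=t_2=1$, gives
$$D*D=3\beta+2\,\frac{q+1}{q-1}\,D-3,\qquad D*\beta=6\,\frac{q^2-1}{q^2-q+1}\,\beta-2D.$$
Eliminating $\beta$ leaves a cubic equation for $D$, so these relations present the quantum cohomology over $\C(q)$. Depending on the sign twist, $R$ is the fibre of $P$ at $q=1$ or at $q=-1$.

For $q=1$, substitute $D=(q-1)\xi$. The relations become
$$(q-1)^2\xi^2=3\beta+2(q+1)\xi-3,\qquad\xi(\beta+2)=\frac{6(q+1)}{q^2-q+1}\,\beta.$$
At $q=1$ they reduce to $4\xi=3-3\beta$ and $\beta^2+17\beta-2=0$. This system has two simple solutions, which lift to $\C[[q-1]]$. The lifts define homomorphisms $P\to\C[[q-1]]$, and hence two distinct homomorphisms $R\to\C$.

At $q=-1$ the relations are regular, and reduce to $3\beta=D^2+3$ and $D^3+9D=0$. The same argument gives three homomorphisms.
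\end{proof}

\end{document}
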